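\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[all,cmtip]{xy}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Zl}{\mathbb{Z}_\ell}
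\newcommand{\pD}{{}^pD}
\newcommand{\pH}{{}^pH}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hl}{\overleftarrow{h}}
\newcommand{\hr}{\overrightarrow{h}}

\title[The Atiyah-Bott formula for shtukas]{The Atiyah-Bott formula for shtukas and connectivity of Hecke functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stack of shtukas is the fiber product of a Hecke stack with the graph of Frobenius on $\Bun_G$. We prove that it has the cohomology of the corresponding homotopy fiber product, in a range of degrees that grows linearly with the number of legs. This holds at any level, and with integral or torsion coefficients prime to the characteristic. Together with the Atiyah-Bott formula, it shows that the rational cohomology in this range is that of a product of Schubert varieties. For $\GL_2$ the range reaches the middle degree, up to a constant depending on the genus and the level. The main input is a connectivity estimate: the lowest perverse cohomology sheaves of any Hecke transform are constant.
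\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History}
Let $X$ be a smooth projective curve over $\Fq$ and $G$ a split reductive group. The Atiyah-Bott formula says that the rational cohomology of each component of $\Bun_G$ is freely generated by the K\"unneth components of characteristic classes~\cite{AB}. Gaitsgory and Lurie proved it for \'etale cohomology and deduced Weil's conjecture on Tamagawa numbers~\cite{GL,Ga15}. Their first step, non-abelian Poincar\'e duality, recovers the homology of $\Bun_G$ from arbitrary modifications of one bundle at arbitrary finite sets of points. Their second step was simplified by Ho~\cite{Ho}, by means of connectivity estimates.

Weil's conjecture concerns the groupoid $\Bun_G(\Fq)$, which is the stack of shtukas without legs. Stacks of shtukas with legs play the role of Shimura varieties over function fields, and their cohomology realizes the Langlands correspondence~\cite{Dr,LL,VL}. One would like an Atiyah-Bott formula for them too.

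Locally symmetric spaces suggest what to expect. By work of Matsushima, Borel, and Vogan-Zuckerman~\cite{Ma,Bo,VZ}, their rational cohomology in low degrees is that of the compact dual. The proofs use harmonic analysis and say nothing about torsion. For shtukas, Feng, Yun and Zhang~\cite{FYZ} recently used the Atiyah-Bott formula to construct a ring of tautological classes. They expect it to account for the contribution of the trivial representation.

\subsection{Prerequisites and guides to the literature}
We use perverse sheaves on algebraic stacks and the basic geometry of shtukas. Both are recalled, with references, in \S\ref{sec:prelim}. The Atiyah-Bott formula is used only in \S\ref{sec:taut}. We do not use the geometric Satake equivalence or any form of the Langlands correspondence.

\subsection{What does this paper do?}
We compute the cohomology of stacks of shtukas, including its torsion, in a stable range. To do so we prove a statement in the spirit of non-abelian Poincar\'e duality for \emph{bounded} modifications at \emph{finitely many fixed} points, with an explicit range of validity.

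Assume that the derived group $G'$ of $G$ is simply connected, as it is for $\GL_n$. Fix a level $N\subset X$, geometric points $x_1,\dots,x_r$ of $X\setminus N$, and dominant coweights $\mu_1,\dots,\mu_r$. After fixing determinants (see \S\ref{subsec:stacks}), the stack of shtukas is defined by a cartesian square
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\Sht \ar[r]^{\iota}\ar[d] & \Hk \ar[d]^{f}\\
Y_0 \ar[r]^-{\Gamma} & Y_0\times Y_r .
}}
\end{equation}
Here $Y_0$ and $Y_r$ are stacks of $G$-bundles with level structure and fixed determinant, $\Hk$ classifies chains of modifications bounded by the $\mu_j$, and $\Gamma$ is the graph of Frobenius. The map $f$ is affine, and in general it is neither smooth nor proper. We show that in low degrees it nevertheless behaves like a fibration.

\subsection{An outline of our results}\label{subsec:outline}

\subsubsection{The range}
Let $\delta(\mu)+1$ be the smallest dimension of a Schubert cell that lies in the connected component of $\Gr_{\leq\mu}$ in the affine Grassmannian but not in $\Gr_{\leq\mu}$. If $G'$ is simple and $\mu$ is not central, then $\delta(\mu)\geq1$. With $g$ the genus of $X$, put
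\[
\delta=\sum_{j=1}^r\delta(\mu_j),\qquad
m=\Big(\operatorname{rk}G'+\sum_{\alpha>0}(1+\operatorname{ht}\alpha)\Big)g+\dim G'\cdot\deg N .
\]
The constant $m$ depends neither on the legs nor on $q$ or the coefficients.

\subsubsection{Hecke functors}
Let $T_\mu$ be the Hecke functor attached to the constant sheaf on $\Gr_{\leq\mu}$.

\begin{thm}[Theorems~\ref{thm:gap} and~\ref{thm:fibration}]\label{thm:intro-gap}
Let $\Lambda$ be $\mathbb Z/\ell^a$ or $\Ql$, with $\ell\nmid q$.
\begin{enumerate}[(i)]
\item If $P$ lies in perverse degrees $\geq b$, then $\pH^i(T_\mu P)$ is constant for $i<b+\delta(\mu)$.
\item The sheaves $R^if_*\Lambda$ on $Y_0\times Y_r$ are constant for $i<\delta-m$.
\end{enumerate}
\end{thm}

\subsubsection{Shtukas}
The following is our main result.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro-main}
With coefficients in $\mathbb Z/\ell^a$, $\Zl$ or $\Ql$, the natural map
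\[
C^*(\Hk)\otimes_{C^*(Y_0\times Y_r)}C^*(Y_0)\longrightarrow C^*(\Sht)
\]
is an isomorphism on $H^i$ for $i<\delta-2m$.
\end{thm}

In particular these groups are finitely generated, although $\Sht$ is not of finite type, and $G'(\mathcal O_N)$ acts trivially on them (Corollary~\ref{cor:level}).

\subsubsection{Tautological classes}
Rationally, the Atiyah-Bott formula evaluates the left hand side.

\begin{thm}[Theorem~\ref{thm:rational}]\label{thm:intro-rational}
Tautological classes define a ring homomorphism
\[
\bigotimes_{j=1}^rH^*(\Gr_{\leq\mu_j},\Ql)\longrightarrow H^*(\Sht,\Ql),
\]
which is an isomorphism in degrees $i<\delta-2m$.
\end{thm}

A version with moving legs is given in \S\ref{subsec:moving}. It shows that, in a stable range, the tautological classes satisfy no relations beyond those found in~\cite{FYZ}.

\begin{rmk}
Take $\GL_2$-shtukas with $r$ minuscule legs. Then $\delta=r=\dim\Sht$. In degrees $i<r-6(g+\deg N)$, the rational cohomology of $\Sht$ is that of $(\mathbb P^1)^r$. Cuspidal representations contribute in degree $r$, so only the constant can be improved. For $X=\mathbb P^1$ and $N=\emptyset$ we obtain every degree below the middle. For $\GL_n$ and the $s$-th fundamental coweight, $\delta(\mu)=\min(s,n-s)$, which is the Vogan-Zuckerman bound for $U(s,n-s)$.

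We do not know whether the term $2m$ can be removed in general. In particular, our range is not uniform in the level.
\end{rmk}

\subsection{A sketch of the method}
Enlarging $\Gr_{\leq\mu}$ adds only cells of dimension $>\delta(\mu)$. By Artin's vanishing theorem, this does not change the lowest $\delta(\mu)$ perverse cohomology sheaves of $T_\mu P$. We may therefore compute them using the whole affine Grassmannian, which depends only on the restriction of a bundle to the punctured curve. Hence they are locally constant, and then constant, since our stacks of bundles are simply connected.

Thus, modulo constant sheaves, the $j$-th leg raises connectivity by $\delta(\mu_j)$. The sheaf $f_*\Lambda$ is obtained by applying $r$ Hecke functors to the diagonal. Starting from the diagonal costs $m$ degrees, and restricting to the graph of Frobenius costs $m$ more. Neither loss depends on $r$. No compactification of $\Sht$ is needed.

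\subsection{Relation to earlier work}
Exactness of Hecke functors modulo degenerate objects goes back to Gaitsgory~\cite{Ga04}. F\ae rgeman and Raskin proved it on the tempered quotient for general $G$~\cite{FR}, and F\ae rgeman studied the maximally anti-tempered objects~\cite{Fa}. Theorem~\ref{thm:intro-gap} is a quantitative statement in which only constant sheaves are discarded, and it allows torsion coefficients and any level. The use of Artin's theorem on Schubert cells is standard, see for example~\cite{ArB}. The proof of Proposition~\ref{prop:pi1} adapts the usual argument for the connectedness of $G(X\setminus x)$, see~\cite{LS}.

Xue proved that the cohomology of shtukas is finitely generated over Hecke algebras~\cite{Xu}. Without level and with characteristic zero coefficients, it is described spectrally in~\cite{AGKRRV}; see~\cite{GLR} for the related filtration by nilpotent orbits. The tautological classes and their relations are due to~\cite{FYZ} in the minuscule case. We know of no earlier stable range theorem for shtukas.

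\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
The curve $X$ is smooth, projective and geometrically connected over $\Fq$, and $N\subset X$ is a finite subscheme, possibly empty. The group $G$ is split, connected and reductive. Its derived group $G'$ is non-trivial and simply connected, with Lie algebra $\mathfrak g'$. We write $\det\colon G\to G^{\ab}=G/G'$, and fix a split maximal torus and a Borel subgroup $T\subset B$.

Everything is base changed to an algebraically closed field $k\supset\Fq$, and Tate twists are omitted. Unless stated otherwise, $\Lambda$ is $\mathbb Z/\ell^a$ or $\Ql$. We write $C^*(-)=R\Gamma(-,\Lambda)$. For a stack that is not quasi-compact, this is the limit over its quasi-compact open substacks. Tensor products of complexes are derived.

\subsection{Sheaves on stacks}
We use the six operations and the perverse $t$-structure on algebraic stacks~\cite{LO,LZ}. Our complexes are bounded and constructible on each quasi-compact open substack. The following facts reduce to the case of schemes.
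\begin{enumerate}[(P1)]
\item If $u$ is smooth of relative dimension $e$, then $u^*[e]$ is $t$-exact. If $W$ is a smooth connected variety, then shifted pullback along $W\times S\to S$ is fully faithful on perverse sheaves, and its image is closed under subquotients~\cite[4.2.5, 4.2.6.2]{BBD}.
\item If $u$ is affine, then $u_!$ is left $t$-exact. If $u$ is schematic and separated, with fibers of dimension $\leq e$, then $u_!(\pD^{\leq b})\subset\pD^{\leq b+e}$~\cite[4.1.2, 4.2.4]{BBD}.
\item On a stack of dimension $\leq e$, we have $\Lambda\in\pD^{\leq e}$ and $\pD^{\geq b}\subset D^{\geq b-e}$.
\item For $Z$ of finite type, $*$-pushforward commutes with base change along $\pr\colon Z\times S\to S$, and $\pr_*\pr^*A\simeq A\otimes C^*(Z)$~\cite{De}.
\end{enumerate}

\subsection{The affine Grassmannian}
The reduced affine Grassmannian $\Gr$ of $G$ is paved by its Iwahori orbits. These are affine spaces, which we call cells. For dominant $\lambda$, the Schubert variety $\Gr_{\leq\lambda}$ is a finite union of cells. The connected component containing $\Gr_{\leq\mu}$ is the filtered union of the $\Gr_{\leq\lambda}$ with $\det\lambda=\det\mu$.

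The integer $\delta(\mu)$ was defined in \S\ref{subsec:outline}. We have $\delta(-w_0\mu)=\delta(\mu)$, since $-w_0$ is induced by an automorphism of $G$ preserving $B$. If $G'$ is simple, each component has exactly one cell of dimension one, and this cell lies in every Schubert variety of positive dimension in that component. So $\delta(\mu)\geq1$ for non-central $\mu$. The values for $\GL_n$ quoted above follow by comparing Betti numbers.

\subsection{Bundles and shtukas}\label{subsec:stacks}

\subsubsection{Bundles}
Let $\Bun_{G,N}$ classify $G$-bundles on $X$ trivialized along $N$. For $D\in\Bun_{G^{\ab},N}(k)$, let $Y_D$ be the fiber of $\Bun_{G,N}\to\Bun_{G^{\ab},N}$ over $D$. It is smooth, with affine diagonal, of dimension
\[
d=(g-1+\deg N)\dim G'.
\]
The first order deformations of a point $E$ are given by $H^1(X,\mathfrak g'_E(-N))$.

A \emph{modification} $E\dashrightarrow E'$ is an isomorphism outside a finite subset of $X\setminus N$ that respects the level structures. If $E$ and $E'$ are points of the same $Y_D$, we also require it to induce the identity of $D$. A modification at $x$ is \emph{bounded by $\mu$} if, after trivializing $E'$ on the formal disc at $x$, it defines a point of $\Gr_{\leq\mu}$.

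\subsubsection{Hecke stacks}
Fix $x_1,\dots,x_r\in(X\setminus N)(k)$, not necessarily distinct, and dominant coweights $\mu_1,\dots,\mu_r$. Fix a chain $D_0\dashrightarrow\cdots\dashrightarrow D_r$ of $G^{\ab}$-bundles with level structure whose $j$-th step is a modification at $x_j$ of type $\det\mu_j$. Put $Y_j=Y_{D_j}$.

The stack $\Hk$ classifies lifts $E_0\dashrightarrow\cdots\dashrightarrow E_r$ of this chain whose $j$-th step is a modification at $x_j$ bounded by $\mu_j$. Let $p_j\colon\Hk\to Y_j$ be the projections and $f=(p_0,p_r)$. The map $p_r$ is a tower of fiber bundles with fibers $\Gr_{\leq\mu_j}$. For $n\gg0$ put
\[
\cB_j=[G(\mathcal O_{x_j}/\mathfrak m_{x_j}^n)\backslash\Gr_{\leq\mu_j}],\qquad \cB=\prod_j\cB_j .
\]
Restriction to the formal discs gives $\epsilon\colon\Hk\to\cB$, and $(p_r,\epsilon)\colon\Hk\to Y_r\times\cB$ is smooth.

\subsubsection{Shtukas}
Let $F$ be the $k$-linear Frobenius endomorphism of a stack defined over $\Fq$. Suppose we are also given an isomorphism $D_r\simeq F(D_0)$, so that our chain is a $G^{\ab}$-shtuka. Then $F$ maps $Y_0$ to $Y_r$. We put $\Gamma=(\id,F)$ and define $\Sht$ by~\eqref{eq:square}.

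Thus $\Sht$ is a fiber of the determinant map from the usual stack of $G$-shtukas with legs $x_j$ to the stack of $G^{\ab}$-shtukas, which is \'etale over $k$. If $G=G'$, it is the usual stack. Since $(p_r,\epsilon)$ is smooth and $F$ has zero differential, $\epsilon\iota\colon\Sht\to\cB$ is smooth, and its relative dimension is $d$ less than that of $\epsilon$. See~\cite{Va} and~\cite[\S2]{VL}.

\section{The stack of bundles}\label{sec:Y}
Throughout this section $Y=Y_D$. We bound the number of moduli of $Y$, which is the source of the constant $m$. We then show that $Y$ is simply connected, and deduce that a perverse sheaf which is locally constant along $Y$ is constant along $Y$.

\subsection{The number of moduli}

\begin{lem}\label{lem:size}\leavevmode
\begin{enumerate}[(i)]
\item If $S\subset Y$ is locally closed and its points have automorphism groups of dimension $e$, then $\dim S+e\leq m$.
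\item $Y$ has quasi-compact open substacks whose complements have arbitrarily large codimension.
\end{enumerate}
\end{lem}

\begin{proof}
We use reduction theory in the manner of Harder. Let $E$ be a point of $Y$ over an algebraically closed field $K\supset k$. It admits a reduction to $B$~\cite{DS}. A reduction gives a line bundle $L_\alpha$ for each positive root $\alpha$. The sum $\sum_{\alpha>0}\deg L_\alpha$ is the degree of a subbundle of the adjoint bundle, so it is bounded above. Choose a reduction that maximizes it.

Let $\alpha$ be simple. The reductions that induce the same reduction to the minimal parabolic $P_\alpha$ are the sections of a ruled surface, and such a section has self-intersection $-\deg L_\alpha$. Changing the section changes $\deg L_\alpha$ and $\sum_{\beta>0}\deg L_\beta$ by the same amount. A ruled surface over $X_K$ has a section of self-intersection $\leq g$~\cite{Na}. Hence $\deg L_\alpha\geq-g$. It follows that for every positive root
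\[
\deg L_\alpha\geq-g\operatorname{ht}\alpha,\qquad h^1(L_\alpha)\leq g(1+\operatorname{ht}\alpha).
\]

(i) The induced $T$-bundle, whose determinant is fixed, depends on at most $g\operatorname{rk}G'$ parameters. The $B$-bundle is built from it one root at a time. At each step a lift exists, and $H^1(X_K,L_\alpha)$ acts transitively on the isomorphism classes of lifts. The level structure depends on $\dim G'\cdot\deg N$ parameters. So $E$ descends to a subfield of $K$ of transcendence degree $\leq m$ over $k$.

We may assume $S$ is irreducible. Applying the above to its generic point gives a dominant map to $S$ from a variety of dimension $\leq m$. The non-empty fibers of this map carry free actions of the automorphism groups, so they have dimension $\geq e$.

(ii) The pairs consisting of a point of $Y$ and a $B$-reduction of degree $\nu\in X_*(T)$ form a quasi-compact stack, representable over $Y$. Its dimension is $c-\langle2\rho,\nu\rangle$, with $c$ independent of $\nu$. By the above, $Y$ is covered by the images of those stacks for which $\langle\alpha,\nu\rangle\geq-g$ for all simple $\alpha$. Since $\det\nu$ is fixed, only finitely many such $\nu$ have $\langle2\rho,\nu\rangle$ below a given bound.
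\end{proof}

\begin{cor}\label{cor:graph}
Let $\Delta$ be the diagonal of $Y_0$ and $\Gamma$ the graph of Frobenius. Then $\Delta_!\Lambda$ and $\Gamma_!\Lambda$ lie in $\pD^{\leq m}$.
\end{cor}

\begin{proof}
The assertion is local on the first factor, so we may replace $Y_0$ by a quasi-compact open substack. Stratify it by the dimension $e$ of the automorphism groups. On a stratum $S$, the non-empty fibers of $\Delta$ and $\Gamma$ are torsors under groups of dimension $e$. By (P2) and (P3), the pushforward of $\Lambda_S$ lies in $\pD^{\leq\dim S+e}$. Now apply Lemma~\ref{lem:size}(i).
\end{proof}

\subsection{Simple connectivity}

\begin{lem}\label{lem:chart}
Let $y\in Y(k)$ and $x\in(X\setminus N)(k)$. There are a smooth connected variety $W$, a point $0\in W$, and a family $y\dashrightarrow y_w$ of modifications at $x$, equal to the identity at $w=0$, such that the resulting map $W\to Y$ is smooth.
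\end{lem}

\begin{proof}
Since $G'$ is simply connected, $\mathfrak g'$ is spanned by the tangent vectors of finitely many conjugates $u_s\colon\mathbb G_a\to G'$ of root subgroups. Trivialize $y$ on the formal disc at $x$, and let $z$ be a uniformizer. Regluing by
\[
\prod_s\prod_{i=1}^n u_s(t_{s,i}z^{-i})
\]
gives a family of modifications over the affine space with coordinates $t_{s,i}$. The image of its differential at $0$ is the image of
\[
z^{-n}\mathfrak g'[[z]]/\mathfrak g'[[z]]\to H^1(X,\mathfrak g'_y(-N)).
\]
This map is onto for $n\gg0$, because $X\setminus x$ is affine. Take for $W$ a neighborhood of $0$.
\end{proof}

\begin{prop}\label{prop:pi1}
The stack $Y$ is connected, and every locally constant sheaf of sets on $Y$ is constant.
\end{prop}

\begin{proof}
Let $\mathcal O$ be the semi-local ring of $X$ along $N$ and $I$ the ideal of $N$. If $N=\emptyset$, we take $\mathcal O=I=k(X)$. A bundle with a $B$-reduction is trivial over $\mathcal O$. The trivialization can be made compatible with the level structure and with a fixed trivialization of $D$. Indeed, $\det$ has a section, and $G'(\mathcal O/I)$ is generated by root subgroups, so $G'(\mathcal O)$ surjects onto it. Hence any two $k$-points of $Y$ are related by a modification. Moreover, the group of modifications $y\dashrightarrow y$ is isomorphic to
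\[
H=\ker\big(G'(\mathcal O)\to G'(\mathcal O/I)\big).
\]

For a finite set $\Sigma\subset X\setminus N$, let $\Gr_\Sigma(y)\to Y$ classify the modifications of $y$ at $\Sigma$. It is a product of affine Grassmannians of $G'$, so $Y$ is connected. Each Schubert variety is the image of a tower of $\mathbb P^1$-bundles under a proper map with connected fibers. So locally constant sheaves on $\Gr_\Sigma(y)$ are constant.

Let $\cI$ be a locally constant sheaf on $Y$. By the above, a modification $\phi\colon y\dashrightarrow y'$ gives a bijection $\tau_\phi\colon\cI_y\to\cI_{y'}$, independent of $\Sigma$. These bijections are compatible with composition, because $\phi$ identifies $\Gr_\Sigma(y)$ with $\Gr_\Sigma(y')$ over $Y$. If $\phi_w\colon y\dashrightarrow y_w$ is a family over a connected variety $W$, then the $\tau_{\phi_w}$ trivialize the pullback of $\cI$ to $W$.

We claim that $\tau_\phi=\id$ for $\phi\in H$. The last observation shows that $\tau_{\phi_t}$ is independent of $t$ for any family $\phi_t\in H$ parametrized by $\mathbb A^1$. So $\tau$ kills every $G'(\mathcal O)$-conjugate of a root element $x_\alpha(c)$ with $c\in I$. These elements generate $H$. For $N=\emptyset$ this is standard. Otherwise, an element of $H$ lies in the big cell, so it is a product of elements $x_\alpha(c)$ and $\alpha^\vee(1+c)$ with $c\in I$, and
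\[
\alpha^\vee(1+c)=x_\alpha(c)\cdot\Big(x_{-\alpha}(1)\,x_\alpha\big(\tfrac{-c}{1+c}\big)\,x_{-\alpha}(-1)\Big)\cdot x_{-\alpha}(-c).
\]

Thus $\tau_\phi$ depends only on $y$ and $y'$, and all stalks of $\cI$ at $k$-points are canonically identified. On each chart of Lemma~\ref{lem:chart}, these identifications come from a trivialization of $\cI$. The trivializations agree on overlaps, since they agree at $k$-points.
\end{proof}

\subsubsection{}\label{ss:cochains}
By Lemma~\ref{lem:size}(ii), each $H^i(Y,\mathbb F_\ell)$ is finite and can be computed on a quasi-compact open substack. So the K\"unneth formula in (P4) holds for $Z=Y$ and $A$ bounded below. By Proposition~\ref{prop:pi1}, $H^0(Y,\mathbb F_\ell)=\mathbb F_\ell$ and $H^1(Y,\mathbb F_\ell)=0$. Taking a minimal free model of $C^*(Y,\Zl)$, we see that the cone of $\Lambda\to C^*(Y)$ is represented by a complex of finite free $\Lambda$-modules in degrees $\geq2$. The same then holds for $Y_0\times Y_r$.

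\subsection{Sheaves that are constant along $Y$}
Let $S$ be an algebraic stack locally of finite type, and $\pr\colon Y\times S\to S$ the projection.

\begin{defn}
We write $\cC(Y;S)$ for the category of perverse sheaves on $Y\times S$ of the form $\pr^*A[d]$, with $A$ perverse on $S$.
\end{defn}

\begin{lem}\label{lem:serre}\leavevmode
\begin{enumerate}[(i)]
\item Let $P$ be perverse on $Y\times S$. Suppose every $k$-point of $Y$ lies in the image of a smooth map $W\to Y$, with $W$ a connected variety, such that $P|_{W\times S}$ is a pullback from $S$. Then $P\in\cC(Y;S)$.
\item The category $\cC(Y;S)$ is closed under subquotients and extensions.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $y\in Y(k)$ and put $A=P|_{y\times S}[-d]$, which is perverse by the hypothesis. To a scheme $V$ smooth over $Y$, assign the set of isomorphisms between $\pr^*A[d]$ and $P$ over $V\times S$. This is a sheaf on $Y$, since morphisms of perverse sheaves glue. By the full faithfulness in (P1), it is constant on each $W$. Its stalk at $y$ is non-empty, so it has a global section by Proposition~\ref{prop:pi1}.

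(ii) Closure under subquotients follows from (i) and (P1). For perverse $A$, the cone of $A\to\pr_*\pr^*A$ lies in $\pD^{\geq2}$ by \S\ref{ss:cochains}. So $\pr^*$ is bijective on $\mathrm{Hom}$ and $\mathrm{Ext}^1$ between perverse sheaves, which gives closure under extensions.
\end{proof}

\section{Connectivity of Hecke functors}
The goal of this section is to prove Theorem~\ref{thm:intro-gap}. We treat one leg first, carrying along a parameter stack $S$ so that the result can be iterated.

\subsection{The statement}

\subsubsection{}
Fix $x\in(X\setminus N)(k)$, a dominant coweight $\mu$, and a modification $D\dashrightarrow D'$ at $x$ of type $\det\mu$. Put $Y=Y_D$ and $Y'=Y_{D'}$. For dominant $\lambda$ with $\det\lambda=\det\mu$, consider the one step Hecke stack
\[
Y\xleftarrow{\ \hl\ }\Hk_\lambda\xrightarrow{\ \hr\ }Y'.
\]
The map $\hr$ is a fiber bundle with fiber $\Gr_{\leq\lambda}$. For a complex $P$ on $Y\times S$, put
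\[
T_\lambda P=(\hr\times\id)_*(\hl\times\id)^*P.
\]
If $\lambda\geq\mu$, restriction gives a map $T_\lambda P\to T_\mu P$.

\begin{thm}\label{thm:gap}
Let $P\in\pD^{\geq b}(Y\times S)$. Then $T_\mu P\in\pD^{\geq b}(Y'\times S)$, and
\[
\pH^i(T_\mu P)\in\cC(Y';S)\qquad\text{for } i<b+\delta(\mu).
\]
\end{thm}

\subsection{Enlarging the Schubert variety}

\subsubsection{}
Fix $\lambda$, and trivialize $D'$ on the formal disc at $x$. Let $\widetilde Y'\to Y'$ classify compatible trivializations of the $G$-bundle along the divisor $nx$. It is smooth and surjective, of relative dimension $e=n\dim G'$. For $n\gg0$ we have $\Hk_\lambda\times_{Y'}\widetilde Y'\simeq\widetilde Y'\times\Gr_{\leq\lambda}$, and $\hl$ induces a map $\pi$ from this stack to $Y$.

\begin{lem}\label{lem:smooth}
For $n\gg0$, the map $(\pi,\pr_2)\colon\widetilde Y'\times\Gr_{\leq\lambda}\to Y\times\Gr_{\leq\lambda}$ is smooth of relative dimension $e$.
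\end{lem}

\begin{proof}
Both sides are smooth over $\Gr_{\leq\lambda}$, so it is enough to check that the differential is surjective on each fiber. At a modification $E\dashrightarrow E'$, the differential is the map on $H^1$ induced by the inclusion $\mathfrak g'_{E'}(-N-nx)\subset\mathfrak g'_E(-N)$. It is surjective because the quotient is a torsion sheaf.
\end{proof}

\begin{lem}\label{lem:stable}
Let $P\in\pD^{\geq b}(Y\times S)$. Then $T_\mu P\in\pD^{\geq b}$. For $\lambda\geq\mu$, the map $T_\lambda P\to T_\mu P$ is an isomorphism on $\pH^i$ for $i<b+\delta(\mu)$.
\end{lem}

\begin{proof}
For a cell $C\subset\Gr_{\leq\lambda}$, consider
\[
Y\times S\xleftarrow{\ \pi_C\ }\widetilde Y'\times C\times S\xrightarrow{\ \pr_C\ }\widetilde Y'\times S .
\]
By Lemma~\ref{lem:smooth}, $\pi_C$ is smooth of relative dimension $e+\dim C$. The map $\pr_C$ is affine. So (P1) and (P2) give
\[
\pr_{C!}\,\pi_C^*P\in\pD^{\geq b+e+\dim C}.
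\]
By proper base change, the pullback of $T_\mu P$ to $\widetilde Y'\times S$ is a finite extension of these complexes, for $C\subset\Gr_{\leq\mu}$. This proves the first claim.

Likewise, the pullback of the fiber of $T_\lambda P\to T_\mu P$ is a finite extension of these complexes for $C\not\subset\Gr_{\leq\mu}$. Such cells have dimension $\geq\delta(\mu)+1$. Hence the fiber lies in $\pD^{\geq b+\delta(\mu)+1}(Y'\times S)$, which proves the second claim.
\end{proof}

\subsubsection{} We can now finish the proof.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $y\in Y'(k)$, and let $W\to Y'$ be the family $y\dashrightarrow y_w$ of modifications at $x$ given by Lemma~\ref{lem:chart}. Let $\Gr(y)\to Y$ classify all modifications $E\dashrightarrow y$ at $x$ that lift $D\dashrightarrow D'$. As a topological space, it is the union of the Schubert varieties $\Gr_{\leq\nu}(y)$.

Composition with $y\dashrightarrow y_w$ identifies the modifications $E\dashrightarrow y$ with the modifications $E\dashrightarrow y_w$. So each $Z_\lambda=\Hk_\lambda\times_{Y'}W$ is a closed subscheme of $W\times\Gr(y)$, compatibly with the maps to $Y$ and to $W$. Since $W$ is of finite type, we can choose $\nu$, and then $\lambda\geq\mu$, such that as closed subsets
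\[
Z_\mu\subset W\times\Gr_{\leq\nu}(y)\subset Z_\lambda .
\]
By proper base change, the restriction of $T_\lambda P\to T_\mu P$ to $W\times S$ therefore factors as
\[
T_\lambda P|_{W\times S}\to\pr^*\big(T_\nu P|_{y\times S}\big)\to T_\mu P|_{W\times S}.
\]
Let $i<b+\delta(\mu)$. By Lemma~\ref{lem:stable} and (P1), the restriction of $\pH^i(T_\mu P)$ to $W\times S$ is, up to shift, a direct summand of a perverse cohomology sheaf of the middle term. By (P1) again, it is a pullback from $S$. We conclude by Lemma~\ref{lem:serre}(i).
\end{proof}

\subsection{Many legs}
We return to $f\colon\Hk\to Y_0\times Y_r$. Frobenius plays no role in this subsection.

\begin{thm}\label{thm:fibration}
There is a fiber sequence $L\to f_*\Lambda\to Q$ on $Y_0\times Y_r$ such that
\begin{enumerate}[(i)]
\item $L$ is bounded and lies in degrees $<\delta-m$, and its cohomology sheaves are constant;
\item $Q\in\pD^{\geq2d+\delta-m}$.
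\end{enumerate}
In particular, $R^if_*\Lambda$ is constant for $i<\delta-m$.
\end{thm}

\begin{proof}
Let $f_j$ be the map to $Y_0\times Y_j$ from the stack of chains $E_0\dashrightarrow\cdots\dashrightarrow E_j$, and put $K_j=f_{j*}\Lambda[2d]$. We regard $S=Y_0$ as the parameter. By Lemma~\ref{lem:smooth}, each $\hl$ is, smooth locally on its source, a smooth map followed by a projection. So smooth base change and (P4) give
\[
K_j\simeq T_{\mu_j}K_{j-1}.
\]
The complex $K_0=\Delta_*\Lambda[2d]$ is the Verdier dual of $\Delta_!\Lambda$, so it lies in $\pD^{\geq-m}$ by Corollary~\ref{cor:graph}. By Theorem~\ref{thm:gap}, so do all the $K_j$.

Put $b_j=\delta(\mu_1)+\dots+\delta(\mu_j)-m$. We show by induction that
\[
\pH^i(K_j)\in\cC(Y_j;Y_0)\qquad\text{for } i<b_j .
\]
For $j=0$ these sheaves vanish. For the inductive step, apply $T_{\mu_j}$ to
\[
{}^p\tau^{<b_{j-1}}K_{j-1}\to K_{j-1}\to{}^p\tau^{\geq b_{j-1}}K_{j-1}.
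\]
The first term is a finite extension of complexes $\pr^*A$, and $T_{\mu_j}(\pr^*A)\simeq\pr^*A\otimes\hr_*\Lambda$. The cohomology sheaves of $\hr_*\Lambda$ are locally constant with free stalks, hence constant. So all perverse cohomology sheaves of the transform of the first term lie in $\cC(Y_j;Y_0)$. The same holds in degrees $<b_j$ for the transform of the third term, by Theorem~\ref{thm:gap}. The long exact sequence and Lemma~\ref{lem:serre}(ii) complete the induction.

Thus, for $i<\delta-m$, the sheaf $\pH^i(K_r)$ is a pullback from $Y_0$. Reversing the chain replaces each $\mu_j$ by $-w_0\mu_j$ and does not change $\delta$, so it is also a pullback from $Y_r$. Hence it is a constant sheaf shifted by $[2d]$. Now take
\[
L=({}^p\tau^{<\delta-m}K_r)[-2d],\qquad Q=({}^p\tau^{\geq\delta-m}K_r)[-2d].
\]
The last assertion follows since $Q\in D^{\geq\delta-m}$ by (P3).
\end{proof}

\section{The cohomology of shtukas}
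In this section we prove Theorem~\ref{thm:intro-main}. Put $R=C^*(Y_0\times Y_r)$. It acts on $C^*(\Hk)$ through $f^*$ and on $C^*(Y_0)$ through $\Gamma^*$.

\subsection{The statement}

\begin{thm}\label{thm:main}
Let $\Lambda$ be $\mathbb Z/\ell^a$, $\Zl$ or $\Ql$. The map
\[
C^*(\Hk)\otimes_RC^*(Y_0)\to C^*(\Sht)
\]
induced by~\eqref{eq:square} is an isomorphism on $H^i$ for $i<\delta-2m$.
\end{thm}

We will express both sides as functors of $f_*\Lambda$, and then apply Theorem~\ref{thm:fibration}. Until the end of the proof, $\Lambda\neq\Zl$.

\subsection{Two functors}

\subsubsection{}
For a complex $K$ on $Y_0\times Y_r$, put
\[
\Phi(K)=R\Gamma(Y_0\times Y_r,K)\otimes_RC^*(Y_0),\qquad
\Psi(K)=R\Gamma(Y_0,\Gamma^!K)[2d].
\]
The source and target of $\Gamma$ are smooth, so $\Gamma^!\Lambda\simeq\Lambda[-2d]$. The canonical map $\Gamma^*K\otimes\Gamma^!\Lambda\to\Gamma^!K$ then gives a natural transformation
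\[
\beta_K\colon\Phi(K)\to R\Gamma(Y_0,\Gamma^*K)\to\Psi(K).
\]

\begin{lem}\label{lem:identify}
For $K=f_*\Lambda$, the map $\beta_K$ is the map of Theorem~\ref{thm:main}.
\end{lem}

\begin{proof}
Base change gives $\Psi(f_*\Lambda)\simeq R\Gamma(\Sht,\iota^!\Lambda)[2d]$. Under this identification, $\beta_K$ is the map of Theorem~\ref{thm:main} followed by the map induced by the pulled back fundamental class $\Lambda\to\iota^!\Lambda[2d]$. We must show that the latter is an isomorphism.

Locally on a smooth chart of $Y_0\times Y_r$, the map $\Gamma$ is a closed embedding of smooth schemes followed by a smooth map. Both $\Hk$ and $\Sht$ are smooth over $\cB$, and their relative dimensions differ by $d$. So, after base change to $\Hk$, the closed embedding becomes an embedding of stacks smooth over $\cB$, of the same codimension. The claim is now relative purity~\cite[Exp.~XVI, \S3]{SGA4}.
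\end{proof}

\begin{lem}\label{lem:bounds}
If $K\in\pD^{\geq2d+c}$, then $\Phi(K)\in D^{\geq c}$ and $\Psi(K)\in D^{\geq c-m}$.
\end{lem}

\begin{proof}
By (P3), $M=R\Gamma(Y_0\times Y_r,K)$ lies in $D^{\geq c}$. Let $\overline R$ be the cone of $\Lambda\to R$. The bar construction gives an exhaustive filtration of $\Phi(K)$ with graded pieces
\[
M\otimes\overline R^{\otimes s}\otimes C^*(Y_0)[s],\qquad s\geq0.
\]
By \S\ref{ss:cochains}, the $s$-th piece lies in $D^{\geq c+s}$. This proves the first bound. The second follows from Corollary~\ref{cor:graph}, since $\Psi(K)=R\mathrm{Hom}(\Gamma_!\Lambda,K)[2d]$.
\end{proof}

\begin{lem}\label{lem:constant}
If $K$ is bounded and has constant cohomology sheaves, then $\beta_K$ is an equivalence.
\end{lem}

\begin{proof}
For $K=\Lambda$, the map $\beta_K$ is the identity of $C^*(Y_0)$. A finitely generated $\Lambda$-module has a right resolution by finite free modules. Truncating it after $s$ steps leaves a constant sheaf in degree $s$, which lies in $\pD^{\geq2d+s}$. By Lemma~\ref{lem:bounds}, we may let $s$ tend to infinity. This treats a single constant sheaf, and the general case follows by taking extensions.
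\end{proof}

\subsection{The last steps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L\to f_*\Lambda\to Q$ as in Theorem~\ref{thm:fibration}. By Lemma~\ref{lem:bounds}, both $\Phi(Q)$ and $\Psi(Q)$ lie in $D^{\geq\delta-2m}$. So the horizontal maps in
\[
\xymatrix{
\Phi(L)\ar[r]\ar[d]_{\beta_L} & \Phi(f_*\Lambda)\ar[d]^{\beta_{f_*\Lambda}}\\
\Psi(L)\ar[r] & \Psi(f_*\Lambda)
}
\]
are isomorphisms on $H^i$ for $i<\delta-2m$. By Lemmas~\ref{lem:identify} and~\ref{lem:constant}, this proves the theorem for $\mathbb Z/\ell^a$ and $\Ql$.

Now take coefficients in $\Zl$. The groups $H^i(\Hk,\Zl)$ are finitely generated, since $\Hk$ is a bundle over $Y_r$ with projective fibers. Only finitely many pieces of the bar filtration contribute to each degree. So the tensor product has finitely generated cohomology groups, and it reduces modulo $\ell^a$ to the tensor product for $\mathbb Z/\ell^a$. In our range all groups with coefficients in $\mathbb Z/\ell^a$ are therefore finite, and we may pass to the limit over $a$.
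\end{proof}

\begin{cor}\label{cor:level}
Let $\Lambda$ be as in Theorem~\ref{thm:main} and $i<\delta-2m$. Then $H^i(\Sht,\Lambda)$ is finitely generated, and the finite group $G'(\mathcal O_N)$, formed over $\Fq$, acts trivially on it.
\end{cor}

\begin{proof}
Finite generation was just shown. The group acts on the square~\eqref{eq:square} by changing level structures. It acts trivially on the cohomology of $\Hk$, $Y_0$ and $Y_0\times Y_r$, because there the action extends to a connected algebraic group. Let $U$ be a root subgroup of $G'(\mathcal O_N)$. Its order is prime to $\ell$, so replacing each of the three cochain algebras by its $U$-invariants does not change the tensor product. Hence $U$ acts trivially on $H^i(\Sht,\Lambda)$. These subgroups generate $G'(\mathcal O_N)$.
\end{proof}

\section{An application to tautological classes}\label{sec:taut}
We now evaluate the tensor product of Theorem~\ref{thm:main} for $\Lambda=\Ql$.

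\subsection{The statement}
Since $\Gr_{\leq\mu_j}$ is paved by affine spaces, $H^*(\cB_j)$ is a free $H^*(BG)$-module, and its quotient by the ideal generated by $H^{>0}(BG)$ is $H^*(\Gr_{\leq\mu_j})$. We call the classes pulled back from $\cB$ \emph{tautological}. If $\mu_j$ is minuscule, then $\Gr_{\leq\mu_j}=G/P_{\mu_j}$ and $H^*(\cB_j)=H^*(BP_{\mu_j})$, and we recover the characteristic classes of automorphic bundles.

\begin{thm}\label{thm:rational}
The pullback $H^*(\cB)\to H^*(\Sht)$ factors through $\bigotimes_jH^*(\Gr_{\leq\mu_j})$. The resulting homomorphism is an isomorphism in degrees $i<\delta-2m$.
\end{thm}

\subsection{The Atiyah-Bott classes}

\subsubsection{}
Let $\phi_1,\dots,\phi_l$ be free homogeneous generators of $H^*(BG_{\ad})$, of degrees $2e_i$, where $e_i\geq2$. The universal bundle is trivialized along $N$, so each $\phi_i$ gives a class in $H^*(X,N)\otimes H^*(\Bun_{G,N})$. Pairing with $z\in H_s(X,N)$ gives $\phi_i^z\in H^{2e_i-s}(\Bun_{G,N})$. Put
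\[
V=\bigoplus_i\phi_i\otimes H_*(X,N),\qquad V_0=\bigoplus_i\phi_i\otimes H_{\leq1}(X,N).
\]

\begin{thm}[Atiyah-Bott formula]\label{thm:AB}
For every $D$, the classes $\phi_i^z$ induce an isomorphism of graded commutative algebras $\Sym V\simeq H^*(Y_D)$.
\end{thm}

This is the theorem of~\cite{GL,Ga15}, stated also in~\cite[\S6.1]{Ho}. It is applied to the smooth group scheme whose torsors are classified by $Y_D$. That group scheme is an inner form of $G'$ away from $N$, and its fibers over $N$ are vector groups.

\subsubsection{}\label{ss:frob}
The Frobenius of $X\times\Bun_{G,N}$ multiplies the class defined by $\phi_i$ by $q^{e_i}$. So $F^*$ preserves $\phi_i\otimes H_s(X,N)$. Its eigenvalues there are the numbers $q^{e_i}/\gamma$, with $\gamma$ an eigenvalue of Frobenius on $H^s(X,N)$. Since $|\gamma|\leq q$, the operator $1-F^*$ is invertible on $V_0$. Moreover, $F^*\phi_i^{[X]}=q^{e_i-1}\phi_i^{[X]}$.

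\subsection{The cohomology of the Hecke stack}

\subsubsection{}
Put $M=H^*(\Hk)$. For each $j$, choose classes in $H^*(\cB_j)$ lifting a basis of $H^*(\Gr_{\leq\mu_j})$, and let $b_s$ run over their products. By the Leray-Hirsch theorem, the $b_s$ form a basis of $M$ over $p_r^*H^*(Y_r)$. Put
\[
A_0=p_r^*\Sym V_0,\qquad M_0=\bigoplus_sA_0b_s,\qquad c_i=p_r^*\phi_i^{[X]}.
\]

\begin{lem}\label{lem:hecke}\leavevmode
\begin{enumerate}[(i)]
\item $M_0$ is the subalgebra generated by $A_0$ and the tautological classes, and $M$ is the polynomial algebra $M_0[c_1,\dots,c_l]$. The tautological classes induce an isomorphism
\[
\bigotimes_jH^*(\Gr_{\leq\mu_j})\simeq M_0/A_0^{>0}M_0.
\]
\item $p_0^*v=p_r^*v$ for $v\in V_0$.
\item $p_0^*\phi_i^{[X]}-c_i\in M_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $u\in X(k)$ different from the legs, and in $N$ if $N\neq\emptyset$.

(i) As $X$ is connected, $E_j|_{x_j}$ has the same characteristic classes as $E_j|_u\simeq E_r|_u$. The positive degree classes coming from $G^{\ab}$ vanish, because the determinant is fixed. Those coming from $G_{\ad}$ lie in $A_0^{>0}$. So each copy of $H^{>0}(BG)$ maps into $A_0^{>0}$. All the claims follow from this and Theorem~\ref{thm:AB}.

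(ii) The bundles $E_0$ and $E_r$ agree over the complement $X^\circ$ of the legs, and $H_s(X^\circ,N)\to H_s(X,N)$ is surjective for $s\leq1$.

(iii) The Chern characters of representations span $H^{2e}(BG_{\ad})$. So it is enough to show that $(p_{j-1}^*-p_j^*)\,\ch_e(\rho)^{[X]}$ is tautological for each representation $\rho$ of $G_{\ad}$. The Grothendieck-Riemann-Roch theorem gives
\[
\ch_e(\rho)^{[X]}=\ch_{e-1}\big(R\Gamma(X,\rho_E)\big)-(1-g)\,\ch_{e-1}(\rho_E|_u).
\]
The last term is the same for $E_{j-1}$ and $E_j$. For $n\gg0$, the $K$-theory classes of $R\Gamma(X,\rho_{E_{j-1}})$ and $R\Gamma(X,\rho_{E_j})$ on $\Hk$ differ by
\[
\big[\rho_{E_{j-1}}/\rho_{E_j}(-nx_j)\big]-\big[\rho_{E_j}/\rho_{E_j}(-nx_j)\big].
\]
Both terms are vector bundles pulled back from $\cB_j$, once the order of the jets in the definition of $\cB_j$ is large enough. Increasing this order does not change $H^*(\cB_j)$.
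\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
By Theorem~\ref{thm:AB}, $H^*(R)$ is freely generated over $H^*(Y_0)$ by the elements $1\otimes v-F^*v\otimes1$, with $v$ in a basis of $V$. These elements generate the kernel of $\Gamma^*$. Therefore
\[
\Tor^{H^*(R)}\big(M,H^*(Y_0)\big)\simeq\Tor^{\Sym V}(M,\Ql),
\]
where $v\in V$ acts on $M$ through $\theta(v)=p_r^*v-p_0^*F^*v$. By Lemma~\ref{lem:hecke} and \S\ref{ss:frob},
\[
\theta(V_0)=p_r^*V_0,\qquad \theta(\phi_i^{[X]})\in(1-q^{e_i-1})c_i+M_0 .
\]
Since $e_i\geq2$, it follows that $M$ is free over $\Sym V$ with basis $b_s$, and that $M/\theta(V)M\simeq M_0/A_0^{>0}M_0$. So the higher $\Tor$ groups vanish, and the Eilenberg-Moore spectral sequence gives
\[
H^*\big(C^*(\Hk)\otimes_RC^*(Y_0)\big)\simeq M_0/A_0^{>0}M_0\simeq\bigotimes_jH^*(\Gr_{\leq\mu_j})
\]
in all degrees. Now apply Theorem~\ref{thm:main}.
\end{proof}

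\subsection{Moving the legs}\label{subsec:moving}

\subsubsection{}
Assume that the $\mu_j$ are minuscule, and let the legs vary in $(X\setminus N)^r$. Let $Z$ be a connected component of the resulting stack of $G^{\ab}$-shtukas. It is of finite type and \'etale over $(X\setminus N)^r$. Let $\pi\colon\mathcal S\to Z$ be the stack of $G$-shtukas lying over it. The map $\pi$ is smooth, say of relative dimension $e$, and its geometric fibers are the stacks $\Sht$. The classes $b_s$ come from $\prod_jBP_{\mu_j}$, so they are defined on $\mathcal S$.

\begin{cor}\label{cor:moving}
The map $\bigoplus_sH^{i-\deg b_s}(Z)\,b_s\to H^i(\mathcal S)$ is an isomorphism for $i<\delta-2m-1$.
\end{cor}

\begin{proof}
For a quasi-compact open $U\subset\mathcal S$, cup product with the $b_s$ followed by the trace gives a map of constructible complexes on $Z$,
\[
(\pi|_U)_!\Ql[2e]\to\bigoplus_s\Ql[\deg b_s].
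\]
Let $Q_U$ be its cone, which lies in degrees $\leq0$. At a geometric point $z$, the stalk of the source is dual to $C^*(U_z)$. Theorem~\ref{thm:rational} holds over any algebraically closed field. Applied to $z$, it gives
\[
\varinjlim_U\mathcal H^{-i}(Q_U)_z=0\qquad\text{for } i<\delta-2m .
\]
By constructibility and Noetherian induction on $Z$, for each $U$ there is $U'\supset U$ such that $\mathcal H^{-i}(Q_U)\to\mathcal H^{-i}(Q_{U'})$ is zero for all these $i$. Hence the inverse systems $\mathrm{Ext}^i(Q_U,\Ql)$ are pro-zero for $i<\delta-2m$. Since $R\mathrm{Hom}((\pi|_U)_!\Ql[2e],\Ql)\simeq C^*(U)$, the long exact sequence gives the result.
\end{proof}

\begin{rmk}
For $N=\emptyset$, Feng, Yun and Zhang define a ring $C^\mu_G$ by generators and relations and map it onto the tautological ring of the stack of shtukas. They show that $C^\mu_G$ is a flat deformation of $\bigotimes_jH^*(G/P_{\mu_j})$ over $H^*(X^r)$, and they note that the map is not injective in the top degree~\cite[\S1]{FYZ}. By Corollary~\ref{cor:moving}, it is injective in degrees $<\delta-2m-1$. In these degrees its image generates $H^*(\mathcal S)$ as a module over $H^*(Z)$.
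\end{rmk}

\begin{thebibliography}{AGKRRV}

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The Yang-Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, \emph{Automorphic functions as the trace of Frobenius}, preprint (2021).

\bibitem[ArB]{ArB} S. Arkhipov and R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[De]{De} P. Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569.

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{Cohomology of compactified manifolds of modules of $F$-sheaves of rank 2}, J. Soviet Math. 46 (1989).

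\bibitem[DS]{DS} V. G. Drinfeld and C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).

\bibitem[Fa]{Fa} J. F\ae rgeman, \emph{Quasi-tempered automorphic D-modules}, arXiv:2210.09193.

\bibitem[FR]{FR} J. F\ae rgeman and S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[FYZ]{FYZ} T. Feng, Z. Yun and W. Zhang, \emph{Arithmetic volumes of moduli stacks of Shtukas}, arXiv:2601.18557.

\bibitem[Ga04]{Ga04} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).

\bibitem[Ga15]{Ga15} D. Gaitsgory, \emph{The Atiyah-Bott formula for the cohomology of the moduli space of bundles on a curve}, arXiv:1505.02331.

\bibitem[GL]{GL} D. Gaitsgory and J. Lurie, \emph{Weil's conjecture for function fields}, preprint (2014).

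\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue and S. Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

\bibitem[Ho]{Ho} Q. P. Ho, \emph{The Atiyah-Bott formula and connectivity in chiral Koszul duality}, arXiv preprint (2016).

\bibitem[LL]{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[LO]{LO} Y. Laszlo and M. Olsson, \emph{Perverse $t$-structure on Artin stacks}, Math. Z. 261 (2009).

\bibitem[LS]{LS} Y. Laszlo and C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).

\bibitem[LZ]{LZ} Y. Liu and W. Zheng, \emph{Enhanced six operations and base change theorem for higher Artin stacks}, preprint (2012), and \emph{Enhanced adic formalism and perverse $t$-structures for higher Artin stacks}, preprint (2014).

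\bibitem[Ma]{Ma} Y. Matsushima, \emph{On Betti numbers of compact, locally symmetric Riemannian manifolds}, Osaka Math. J. 14 (1962).

\bibitem[Na]{Na} M. Nagata, \emph{On self-intersection number of a section on a ruled surface}, Nagoya Math. J. 37 (1970).

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305.

\bibitem[Va]{Va} Y. Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. 10 (2004).

\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[Xu]{Xu} C. Xue, \emph{Finiteness of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, arXiv:1811.09513.

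\end{thebibliography}
\end{document}
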